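\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title{Tight bounds for piercing axis-parallel boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a finite family of axis-parallel boxes in $\R^d$, at most $k$ of which are pairwise disjoint. We prove that if any two intersecting boxes of $\F$ intersect at a corner, then $O(k)$ points pierce $\F$. This removes a factor $\log\log k$ from a theorem of Chudnovsky, Spirkl and Zerbib. For every $d\ge3$ we also construct families, with unrestricted intersections, that need $\Omega(k(\log k)^{d-2})$ points. This improves a bound of Tomon and matches the upper bound that follows from Zerbib's recent planar theorem, so the order of growth is now known in every dimension. Finally, we show that for $d\ge 6$ the number $2^{d-1}$ of corners in the main theorem of Chudnovsky, Spirkl and Zerbib cannot be lowered, and that for $d\geq 3$ weak $\e$-nets for boxes may need $\Omega(\frac1\e\log\log\frac1\e)$ points, which is tight.
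\end{abstract}

\maketitle

\section{Introduction}

A \emph{box} in $\R^d$ is a product of $d$ closed bounded intervals of positive length, and a \emph{rectangle} is a box in $\R^2$. Let $\F$ be a finite family of boxes. A \emph{matching} in $\F$ is a set of pairwise disjoint members, and a \emph{cover} of $\F$ is a set of points that meets every member. We write $\nu(\F)$ for the largest size of a matching, $\tau(\F)$ for the smallest size of a cover, and $\nu^*(\F)=\tau^*(\F)$ for their fractional relaxations. The \emph{depth} of $\F$ is the largest number of members with a common point. A family of depth $D$ satisfies $\tau(\F)\ge\tau^*(\F)\ge|\F|/D$. Logarithms are in base $2$, and constants in asymptotic notation may depend on $d$.

Let $f_d(k)$ be the maximum of $\tau(\F)$ over families of boxes in $\R^d$ with $\nu(\F)\le k$. Gallai showed that $f_1(k)=k$, and K\'arolyi \cite{karolyi} that $f_d(k)\le k(1+\log k)^{d-1}$. Wegner's conjecture \cite{wegner} that $f_2(k)\le 2k-1$ was disproved in \cite{agrr}. The weaker conjecture of Gy\'arf\'as and Lehel \cite{gl} that $f_2$ is linear was recently confirmed, after progress in \cite{cfps,rek}.

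\begin{theorem}[Zerbib \cite{zerbib}]\label{zerbib}
There is an absolute constant $c$ such that $\tau(\F)\le c\nu(\F)$ for every finite family $\F$ of rectangles.
\end{theorem}

K\'arolyi's recursion then gives $f_d(k)=O(k(\log k)^{d-2})$ for $d\ge2$. The best lower bound so far is the following; see also \cite{tomon2} for a construction of depth two that gives the same bound in $\R^3$.

\begin{theorem}[Tomon \cite{tomon}]\label{tomon}
For $d\ge3$ we have $f_d(k)=\Omega\big(k\,(\log k/\log\log k)^{d-2}\big)$.
\end{theorem}

Better upper bounds hold when the intersections are restricted. Two boxes \emph{intersect at a corner} if a corner (that is, a vertex) of one lies in the other. Given a maximum matching $\M$ in $\F$, call $F\in\F$ \emph{tame} if for each $M\in\M$ that meets $F$, either $F$ contains a corner of $M$ or $M$ contains at least $2^{d-1}$ corners of $F$.

\begin{theorem}[Chudnovsky, Spirkl and Zerbib \cite{csz}]\label{csz}
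Let $\F$ be a finite family of boxes in $\R^d$, and let $k=\nu(\F)$.
\begin{enumerate}
\item If all boxes of $\F$ are tame with respect to some maximum matching, then $\tau(\F)\le(2^d+d^2+4d)k$.
\item If any two intersecting boxes of $\F$ intersect at a corner, then $\tau(\F)=O(k\log\log k)$.
\end{enumerate}
\end{theorem}

A linear bound in (2) was known for $d=2$ \cite{chanhar} and for cubes \cite{csz}. Here we prove it in general, determine the order of $f_d$ for all $d$, and show that the hypothesis in (1) is sharp for $d\ge6$. We now state these results precisely.

\begin{theorem}\label{corner}
There is an absolute constant $c$ such that if $\F$ is a finite family of boxes in $\R^d$ in which any two intersecting boxes intersect at a corner, then $\tau(\F)\le cd^28^d\,\nu(\F)$.
\end{theorem}

The constant must be exponential in $d$, as we note in Section~2. Combining Theorem~\ref{corner} with Theorem~\ref{csz}(1) gives a linear bound under a hypothesis weaker than both hypotheses of Theorem~\ref{csz}.

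\begin{corollary}\label{common}
Let $\M$ be a maximum matching in a finite family $\F$ of boxes in $\R^d$. Suppose that whenever two boxes of $\F$ intersect, either they intersect at a corner or one of them is tame. Then $\tau(\F)=O(\nu(\F))$.
\end{corollary}

Our main result needs no hypothesis on the intersections.

\begin{theorem}\label{main}
For every $d\ge2$ we have $f_d(k)=\Theta\big(k(\log k)^{d-2}\big)$.
\end{theorem}

The new part is the lower bound for $d\ge3$. It holds already for $\tau^*$, and it does not use Theorem~\ref{zerbib}. As in \cite{tomon}, we sample $b$-adic boxes of equal volume. Tomon samples independently, and his argument needs the base $b$ to grow; this is the source of the double logarithm in Theorem~\ref{tomon}. We take $b=2$ and sample in a correlated way, along a tree that groups boxes of similar shape. We then bound the matching number by an $L^2$ argument, in the spirit of the eigenvalue bounds for independent sets \cite{lovasz}.

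The same construction closes the gap in the Ramsey problem for boxes studied in \cite{tomon}.

\begin{corollary}\label{ramsey}
For $d\ge2$, the largest family of boxes in $\R^d$ whose matching number and depth are both at most $k$ has size $\Theta(k^2(\log k)^{d-2})$.
\end{corollary}

In view of Theorem~\ref{corner}, one may hope that in Theorem~\ref{csz}(1) it is enough for $M$ to contain one corner of $F$. This is false. The number of corners of one box that lie in another is zero or a power of $2$, so the next theorem shows that $2^{d-1}$ is the exact threshold when $d\ge6$.

\begin{theorem}\label{threshold}
For every $d\ge6$ and every $r$ there is a finite family $\F$ of boxes in $\R^d$ with $\tau(\F)\ge r\nu(\F)$ and with a maximum matching $\M$ such that, whenever $F\in\F$ meets $M\in\M$, the box $M$ contains at least $2^{d-2}$ corners of $F$.
\end{theorem}

We have not determined the threshold for $d\in\{3,4,5\}$.

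Our last result concerns $\e$-nets. A \emph{weak $\e$-net} for a finite set $P\subseteq\R^d$ is a set of points that meets every box containing at least $\e|P|$ points of $P$. The net is \emph{strong} if it is a subset of $P$. The proof of Theorem~\ref{csz}(2) rests on the following bound.

\begin{theorem}[Aronov, Ezra and Sharir \cite{aes}; Ezra \cite{ezra}]\label{ezra}
Every finite set in $\R^d$ has a weak $\e$-net of size $O(\frac1\e\log\log\frac1\e)$. Consequently $\tau=O(\tau^*\log\log\tau^*)$ for families of boxes in $\R^d$.
\end{theorem}

Pach and Tardos \cite{pt} proved a lower bound of this order for strong nets in the plane, whereas Theorem~\ref{zerbib} gives weak nets of size $O(\frac1\e)$ there. We show that from dimension three on, both bounds in Theorem~\ref{ezra} are tight. In particular, Theorem~\ref{corner} cannot be obtained by improving them.

\begin{theorem}\label{nets}
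There is a constant $c>0$ such that for every $d\ge3$ and every sufficiently small $\e>0$, some finite set in $\R^d$ has no weak $\e$-net with fewer than $\frac c\e\log\log\frac1\e$ points.
\end{theorem}

Section~2 proves Theorem~\ref{corner}. Section~3 sets up the tools for the main construction, which is carried out in Section~4. Theorems~\ref{threshold} and~\ref{nets} are proved in Sections~5 and~6.

\section{Proofs of Theorem~\ref{corner} and Corollary~\ref{common}}

We prove a more general statement. Say that $\F$ is \emph{$s$-marked} if each $B\in\F$ has a set $P(B)$ of at most $s$ points such that for all intersecting $A,B\in\F$, possibly equal, $A$ meets $P(B)$ or $B$ meets $P(A)$. Subfamilies inherit this property, and the families in Theorem~\ref{corner} are $2^d$-marked by their corners.

Let $\F$ be $s$-marked and put $\kappa=2s$. Suppose $w:\F\to\R_{\ge0}$ has total weight $|w|$, and the boxes through any one point have total weight at most $D$. Summing over ordered pairs, including those with $A=B$, we get
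\begin{equation}\label{sparse}
\sum_{A\cap B\ne\emptyset}w(A)w(B)\le2\sum_Bw(B)\sum_{x\in P(B)}\sum_{A\ni x}w(A)\le\kappa D|w|.
\end{equation}
The next observation is essentially \cite[Proposition 2.1]{csz}.

\begin{observation}\label{frac}
We have $\tau^*(\F)\le\kappa\nu(\F)$.
\end{observation}
\begin{proof}
By the Motzkin--Straus theorem \cite{ms}, the left side of \eqref{sparse} is at least $|w|^2/\nu(\F)$. Apply this to a maximum fractional matching, with $D=1$.
\end{proof}

We use the $\e$-net theorem \cite{hw,behw} for boxes, which have VC-dimension $2d$: there is an absolute constant $c_0$ such that for every finitely supported probability measure on $\R^d$ and $0<\delta\le\frac12$, some set of at most $\frac{c_0d}\delta\log\frac1\delta$ points meets all boxes of measure at least $\delta$. Put $\delta=1/(4\kappa^2)$ and $\eta=\frac{c_0d}\delta\log\frac1\delta$.

The idea of placing a small net inside each member of a family of nearly disjoint sets is due to Pyrga and Ray \cite{pr}. Repeated halving is used for rectangles in \cite{rek,zerbib}, with a different halving step.

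\begin{lemma}\label{halve}
Let $r=\tau^*(\F)>0$. There is a set of at most $2r\eta$ points such that the boxes of $\F$ that it misses have fractional covering number at most $r/2$.
\end{lemma}
\begin{proof}
Let $\mu$ be an optimal fractional cover, viewed as a finitely supported measure of mass $r$ with $\mu(B)\ge1$ for all $B\in\F$. For each $B\in\F$ choose a set $N(B)$ of at most $\eta$ points that meets every box $A$ with $\mu(A\cap B)\ge\delta\mu(B)$.

Put $\F_0=\F$. As long as $\tau^*(\F_{j-1})>r/2$, let $\M_j$ be a maximum matching in $\F_{j-1}$, and let $\F_j$ consist of the boxes of $\F_{j-1}$ that miss $N(B)$ for all $B\in\M_j$. Since $N(B)$ meets $B$, the matchings have no common members and the process stops, say after $j\ge1$ steps. Let $\G=\M_1\cup\dots\cup\M_j$ and $m=|\G|$. It suffices to show that $m\le2r$.

By Observation~\ref{frac} we have $m\ge jr/(2\kappa)$. The depth of $\G$ is at most $j$, so by \eqref{sparse} it has at most $\kappa jm$ ordered intersecting pairs. If $B\in\M_i$ and $A\in\M_{i'}$ with $i<i'$, then $A$ misses $N(B)$, and so $\mu(A\cap B)\le\delta\mu(B)\le\delta\mu(A)\mu(B)$. The function $\varphi=\sum_{B\in\G}\one_B/\mu(B)$ has integral $m$, so the Cauchy--Schwarz inequality gives
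\[
\frac{m^2}r\le\int\varphi^2\,d\mu=\sum_{A,B\in\G}\frac{\mu(A\cap B)}{\mu(A)\mu(B)}\le m+\delta\kappa jm.
\]
Thus $m\le r+jr/(4\kappa)\le r+m/2$, as required.
\end{proof}

\begin{theorem}\label{marked}
If $\F$ is $s$-marked, then $\tau(\F)\le cds^3\log(2s)\,\nu(\F)$ for an absolute constant $c$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{halve} repeatedly. A family with $\tau^*<1$ is empty, so we obtain a cover of size at most $4\eta\tau^*(\F)\le4\eta\kappa\nu(\F)$.
\end{proof}

Theorem~\ref{corner} is the case $s=2^d$. For Corollary~\ref{common}, note that the tame boxes include $\M$. Apply Theorem~\ref{csz}(1) to them and Theorem~\ref{corner} to the rest.

A standard product shows that the constant in Theorem~\ref{corner} is exponential in $d$. The squares of side $2$ centred at $(0,2)$, $(\pm2,0)$ and $(\pm1,-2)$ have a $5$-cycle as intersection graph. Their $m$-fold products are $5^m$ cubes in $\R^{2m}$ of depth $2^m$, and $\nu\le5^{m/2}$ by \cite{lovasz}. Hence $\tau/\nu\ge(\sqrt5/2)^m$.

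\section{Definitions and tools}

Fix $d\ge3$ and an integer $R$ that is sufficiently large in terms of $d$. For $\ell\ge0$ put $L_\ell=d^{R3^\ell}$, so that $L_{\ell+1}=L_\ell^3$. For $\ell\geq1$ let $m_\ell=2^{g_\ell}$ be the least power of $2$ with $m_\ell\ge2L_{\ell+1}^d$. Since $R$ is large,
\begin{equation}\label{params}
3g_\ell\le L_{\ell-1}\quad(\ell\ge1)\qquad\text{and}\qquad\prod_{\ell\ge1}\Big(1+\frac d{m_\ell}\Big)\le2.
\end{equation}
Call $n$ \emph{admissible} if, for some $h\ge1$, it is a multiple of $L_h$ and $L_h\le n\le L_{h+1}$. Every interval $[y/2,y]$ with $y\ge L_1$ contains an admissible number. Fix such $n$ and $h$, and put $q=dn-1$. A \emph{type} is a vector $t\in\Z_{\ge0}^d$ with $t_1+\dots+t_d=q$. Vectors are compared coordinatewise.

The first lemma places a constant fraction of all types in a nested system of simplices of the form $\{t:t\ge u\}$, with a margin between consecutive levels.

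\begin{lemma}\label{tree}
There are a set $T$ of types with $n^{d-1}/2\le|T|\le n^{d-1}$, a rooted tree with leaf set $T$, and a vector $u(w)\in\Z^d_{\ge0}$ for each node $w$ other than the root, with the following properties. The root has level $h+1$, the children of a node of level $\ell$ have level $\ell-1$, and each leaf $t$ has level $0$ and $u(t)=t$. Moreover, writing $T(w)$ for the set of leaves below $w$:
\begin{enumerate}
\item a node of level $\ell$ has at most $L_\ell^d$ children;
\item if $w$ has level $1\le\ell\le h$ and $v$ is a child of $w$, then $u(v)_i\ge u(w)_i+L_{\ell-1}$ for all $i$;
\item if $w$ has level $1\le\ell\le h$, then $T(w)=\{t\in T:t\ge u(w)\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T_0$ be the set of the $n^{d-1}$ types with $t_1,\dots,t_{d-1}<n$. Call $j$ a \emph{break} of $t$ if $\sum_{i=1}^d(t_i\bmod d^j)<d^j$. Let $J_\ell$ be the set of integers $j$ with $L_{\ell-1}^2<d^j\le L_\ell$, so that $|J_\ell|=R3^{\ell-1}$. Let $T$ consist of those $t\in T_0$ such that for all $1\le\ell\le h$,
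\begin{itemize}
\item[(a)] $t$ has a break in $J_\ell$, and
\item[(b)] $(t_i\bmod L_{\ell-1}^2)\ge L_{\ell-1}$ for all $1\le i\le d$.
\end{itemize}

Take $t\in T_0$ uniformly at random, and let $j\in J_\ell$. Suppose that the base-$d$ digit of weight $d^{j-1}$ is zero in each of $t_1,\dots,t_{d-1}$. Then $\sigma=\sum_{i<d}(t_i\bmod d^j)<d^j$. As $q\equiv-1\pmod{d^j}$, the residue of $t_d$ is $d^j-1-\sigma$, and so $j$ is a break. These events are independent for different $j$, because $L_h$ divides $n$. Hence (a) fails with probability at most $(1-d^{1-d})^{|J_\ell|}$. Each of $t_1,\dots,t_d$ is uniform modulo $L_{\ell-1}^2$, so (b) fails with probability at most $d/L_{\ell-1}$. For large $R$ these bounds sum over all $\ell$ to at most $1/2$. Thus $|T|\ge n^{d-1}/2$.

For $t\in T$ put $u_0(t)=t$. For $1\le\ell\le h$ let $j$ be the largest break of $t$ in $J_\ell$, and obtain $u_\ell(t)$ by rounding each coordinate of $t$ down to a multiple of $d^j$. Suppose that $t'\in T$ and $t'\ge u_\ell(t)$. The nonnegative vector $t'-u_\ell(t)$ has the same coordinate sum as $t-u_\ell(t)$, and this sum is less than $d^j$. So for every $j'\ge j$, the types $t$ and $t'$ round down to the same multiple of $d^{j'}$. Since their coordinate sums agree, $j'$ is a break of both or of neither. It follows that
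\begin{equation}\label{nested}
u_{\ell'}(t')=u_{\ell'}(t)\qquad\text{for all }\ell\le\ell'\le h.
\end{equation}

The nodes of level $\ell\le h$ are the classes of the partition of $T$ according to the value of $u_\ell$, and $u(w)$ is that value. By \eqref{nested}, each partition refines the next, which defines the tree, and (3) holds. For (1), note that $t-u_\ell(t)\in[0,L_\ell)^d$ and that $|T|\le L_{h+1}^d$. For (2), write $L=L_{\ell-1}$. We have $u_{\ell-1}(t)_i\ge t_i-(t_i\bmod L)$ and $u_\ell(t)_i\le t_i-(t_i\bmod L^2)$. The difference of these two bounds is a multiple of $L$, and it is positive by (b).
\end{proof}

Fix an even integer $b\ge2$. Only $b=2$ is needed for Theorem~\ref{main}; large $b$ is used in Section~5. Write the coordinates of points of $[0,1)^d$ in base $b$. Under Lebesgue measure the digits are independent and uniform. A \emph{$t$-box} is a set obtained by prescribing the first $t_i$ digits of the $i$th coordinate, for each $i$. The $t$-boxes partition $[0,1)^d$, and each has volume $b^{-q}$. They are half-open, but shrinking them slightly gives closed boxes with the same intersection pattern, so we work with them directly.

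Call a node \emph{inner} if its level $\ell$ satisfies $1\le\ell\le h$. The \emph{$i$th block} of such a node $w$ consists of the digit positions $u(w)_i+1,\dots,u(w)_i+3g_\ell$ of the $i$th coordinate. Lemma~\ref{tree} and \eqref{params} give the following.

\begin{observation}\label{blocks}
Let $t\in T$.
\begin{enumerate}
\item The blocks of the inner ancestors of $t$ are pairwise disjoint, and a $t$-box prescribes all digits in them.
\item If $w$ is an inner node and $t\notin T(w)$, then $w$ has a block in which a $t$-box prescribes no digit.
\end{enumerate}
\end{observation}

Let $w$ be an inner node of level $\ell$, let $m=m_\ell$, and let $\mathbb F_m$ be the field with $m$ elements. Using a fixed bijection $\{0,1\}^{3g_\ell}\to\mathbb F_m^3$, read the parities of the digits of $x$ in the $i$th block of $w$ as an element $z_i(x)\in\mathbb F_m^3$. Given $c_w\in\mathbb F_m$, define
\begin{align*}
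A_w&=\{(\alpha,\beta,\alpha\beta+c_w):\alpha,\beta\in\mathbb F_m\},\\
S_w&=\{x\in[0,1)^d:z_1(x)+\dots+z_d(x)\in A_w\}.
\end{align*}
The set $S_w$ has volume $1/m$, and as $c_w$ ranges over $\mathbb F_m$ these sets partition $[0,1)^d$.

We work with real functions in $L^2([0,1)^d)$. Let $E_{w,i}$ be the operator that averages over the digits in the $i$th block of $w$, and put
\[
\Pi_w=\Id-\prod_{i=1}^d(\Id-E_{w,i}).
\]
All these operators, for all inner $w$, are orthogonal projections, and they commute with one another. If $f$ does not depend on one of the blocks of $w$, then $\Pi_wf=f$. In particular $\Pi_w$ fixes constants, and so it preserves integrals.

\begin{lemma}\label{contract}
Let $w$ be an inner node of level $\ell$, and let $m=m_\ell$. If $f$ vanishes outside $S_w$, then
\[
\|\Pi_wf\|^2\le\theta_\ell\|f\|^2,\qquad\text{where }\theta_\ell=\frac1m\Big(1+\frac dm\Big).
\]
\end{lemma}
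\begin{proof}
Fix a nontrivial additive character $\chi$ of $\mathbb F_m$. The Fourier coefficient of $\one_{A_w}$ at $\xi\in\mathbb F_m^3\setminus\{0\}$ is
\[
m^{-3}\sum_{\alpha,\beta}\chi\big(\xi_1\alpha+\xi_2\beta+\xi_3(\alpha\beta+c_w)\big).
\]
If $\xi_3=0$ it vanishes. Otherwise the sum over $\beta$ vanishes for all but one $\alpha$, and the coefficient has absolute value $m^{-2}$. By Parseval's identity, for all functions $\psi,\psi'$ on $\mathbb F_m^3$ and all $a\in\mathbb F_m^3$,
\begin{equation}\label{mixing}
\Big|\E_{z,z'}\,\psi(z)\psi'(z')\Big(\one_{A_w}(z+z'+a)-\frac1m\Big)\Big|\le m^{-2}\|\psi\|\|\psi'\|,
\end{equation}
where the norms are taken in the uniform probability measure.

Let $\varphi=\Pi_wf$ and $\varphi_i=E_{w,i}\prod_{j<i}(\Id-E_{w,j})f$. Then $\varphi=\sum_i\varphi_i$, the $\varphi_i$ are pairwise orthogonal, and $\varphi_i$ does not depend on the $i$th block. Put $\rho=\one_{S_w}-1/m$. Since $E_{w,i}\rho=0$, we have $\int\varphi_i^2\rho=0$.

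For $i\ne j$, fix all digits outside the $i$th and $j$th blocks. Then $\varphi_i$ depends only on the $j$th block and $\varphi_j$ only on the $i$th. We may replace them by their conditional expectations given $z_j$ and $z_i$ respectively, without changing the average of $\varphi_i\varphi_j\rho$ or increasing their norms. Applying \eqref{mixing}, and then Cauchy--Schwarz over the fixed digits, gives $|\int\varphi_i\varphi_j\rho|\le m^{-2}\|\varphi_i\|\|\varphi_j\|$. Therefore
\[
\|\varphi\one_{S_w}\|^2\le\frac1m\|\varphi\|^2+\frac1{m^2}\Big(\sum_i\|\varphi_i\|\Big)^2\le\theta_\ell\|\varphi\|^2.
\]
Finally, $\|\varphi\|^2=\langle\varphi,f\rangle=\langle\varphi\one_{S_w},f\rangle\le\sqrt{\theta_\ell}\,\|\varphi\|\|f\|$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

We keep the notation of Section~3. Given a value $c_w$ for each inner node $w$, let $\G$ be the family of all $t$-boxes, $t\in T$, that lie in $S_w$ for every inner ancestor $w$ of $t$. Put
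\[
p=\prod_{\ell=1}^h\frac1{m_\ell}\qquad\text{and}\qquad N=pb^q.
\]
By Observation~\ref{blocks}(1), $\G$ has exactly $N$ boxes of each type in $T$, so $|\G|=|T|N$. Note that $T$ and $p$ do not depend on $b$.

\begin{lemma}\label{depth}
The values $c_w$ can be chosen so that $\G$ has depth at most $Cn$, where $C$ depends only on $d$.
\end{lemma}
\begin{proof}
Choose the $c_w$ independently and uniformly, and fix $x\in[0,1)^d$. The events $x\in S_w$ are independent, and have probability $1/m_\ell$ at level $\ell$. Define $Z_t=1$ for a leaf $t$, and $Z_w=\one_{S_w}(x)\sum_vZ_v$ for an inner node $w$, where $v$ runs over the children of $w$. The number $Z$ of boxes of $\G$ containing $x$ is the sum of $Z_v$ over the children $v$ of the root.

Put $\lambda=\frac12L_1^{-d}$. We claim that $\E e^{\lambda Z_w}\le1+L_{\ell+1}^{-d}$ for each node $w$ of level $\ell\le h$. This is clear for $\ell=0$. A node of level $\ell\ge1$ has at most $L_\ell^d$ children, whose variables are independent. By induction,
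\[
\E e^{\lambda\sum_vZ_v}\le(1+L_\ell^{-d})^{L_\ell^d}\le e.
\]
For an inner node this gives $\E e^{\lambda Z_w}\le1+(e-1)/m_\ell\le1+L_{\ell+1}^{-d}$, proving the claim. At the root it gives $\E e^{\lambda Z}\le e$.

Hence $Z\ge(dq+1)/\lambda$ with probability at most $e^{-dq}$. The variable $Z$ depends on $x$ only through the parities of $dq$ digits. Since $2^{dq}e^{-dq}<1$, some choice of the $c_w$ gives depth less than $(dq+1)/\lambda\le d^2n/\lambda$.
\end{proof}

The next lemma holds for every choice of the $c_w$.

\begin{lemma}\label{dense}
The intersection graph of every nonempty $\A\subseteq\G$ has average degree at least $pb\,(|\A|/N-2)$. In particular, $\nu(\G)\le2N$.
\end{lemma}
\begin{proof}
For $t\in T$ let $f_t$ be the indicator function of the union of the $t$-boxes in $\A$. Define functions on the tree from the leaves up. For a leaf let $F_t=f_t$. For any other node $w$ let $G_w=\sum_vF_v$, summed over the children of $w$, and if $w$ is inner let $F_w=\Pi_wG_w$. Thus, for $v$ other than the root,
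\[
F_v=\sum_{t\in T(v)}\Pi_{t,v}f_t,
\]
where $\Pi_{t,v}$ is the product of $\Pi_a$ over the inner nodes $a$ on the path from $t$ to $v$, including $v$ if it is inner. We need two facts.

First, if $w$ is inner then $G_w$ vanishes outside $S_w$. Indeed, let $v$ be a child of $w$ and $t\in T(v)$. Then $f_t$ vanishes outside $S_w$. By Observation~\ref{blocks}(1), the operator $\Pi_{t,v}$ averages only over digits outside the blocks of $w$, so it preserves this property.

Second, let $v,v'$ be distinct children of a node, and let $t\in T(v)$ and $t'\in T(v')$. By Observation~\ref{blocks}(2), $\Pi_{t',v'}f_t=f_t$ and $\Pi_{t,v}f_{t'}=f_{t'}$. The operators are self-adjoint and commute, so
\begin{equation}\label{cross}
\langle\Pi_{t,v}f_t,\Pi_{t',v'}f_{t'}\rangle=\langle\Pi_{t',v'}f_t,\Pi_{t,v}f_{t'}\rangle=\langle f_t,f_{t'}\rangle.
\end{equation}

Let $X_w$ be the sum of $\langle f_t,f_{t'}\rangle$ over ordered pairs of distinct $t,t'\in T(w)$; this is nonnegative. By \eqref{cross},
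\[
\|G_w\|^2=\sum_v\|F_v\|^2+X_w-\sum_vX_v.
\]
By the first fact and Lemma~\ref{contract}, $\|F_w\|^2\le\theta_\ell\|G_w\|^2$ for an inner node of level $\ell$. Since $\theta_\ell\le1$, induction on $\ell$ gives, for every node $w$ of level $1\le\ell\le h+1$,
\begin{equation}\label{energy}
\|G_w\|^2\le\theta_1\cdots\theta_{\ell-1}\sum_{t\in T(w)}\|f_t\|^2+X_w.
\end{equation}

Now let $w$ be the root and $V=|\A|b^{-q}$. We have $\sum_t\|f_t\|^2=V$, and $\int G_w=V$ because the projections preserve integrals. By \eqref{params}, $\theta_1\cdots\theta_h\le2p$. So \eqref{energy} yields
\[
V^2\le\|G_w\|^2\le2pV+\sum_{A\ne B}\vol(A\cap B),
\]
where the sum is over ordered pairs in $\A$. Two distinct intersecting boxes of $\G$ have different types, so their intersection has volume at most $b^{-q-1}$. If the average degree is $\Delta$, the last sum is therefore at most $\Delta V/b$. Thus $\Delta\ge b(V-2p)=pb\,(|\A|/N-2)$.
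\end{proof}

From now on, $\G$ is chosen as in Lemma~\ref{depth}.

\begin{proof}[Proof of Theorem~\ref{main}]
For $d=2$ the statement is Theorem~\ref{zerbib} together with $f_2(k)\ge k$. Let $d\ge3$ and let $k$ be large. Choose an admissible $n$ with $\frac1{2d}\log k\le n\le\frac1d\log k$, and take $b=2$. Then $2N\le2^{dn}\le k$. Let $\F$ be the union of $\lfloor k/(2N)\rfloor\ge k/(4N)$ translates of $\G$ placed far apart. By Lemma~\ref{dense}, $\nu(\F)\le k$. Moreover $|\F|\ge k|T|/4\ge kn^{d-1}/8$, and $\F$ has depth at most $Cn$. Hence
\[
\tau(\F)\ge\tau^*(\F)\ge\frac{kn^{d-2}}{8C}=\Omega\big(k(\log k)^{d-2}\big).
\]

For the upper bound we recall K\'arolyi's argument \cite{karolyi}. Let $k/2<\nu(\F)\le k$, and let $a$ be least such that the boxes contained in $\{x_1\le a\}$ have matching number greater than $k/2$. The boxes contained in $\{x_1<a\}$ have matching number at most $\lfloor k/2\rfloor$, and so do those contained in $\{x_1>a\}$. The remaining boxes meet the hyperplane $x_1=a$, and two of them intersect exactly when their sections do. Thus $f_d(k)\le2f_d(\lfloor k/2\rfloor)+f_{d-1}(k)$. Starting from Theorem~\ref{zerbib}, induction gives $f_d(k)\le ck(1+\log k)^{d-2}$.
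\end{proof}

\begin{proof}[Proof of Corollary~\ref{ramsey}]
Such a family has at most $kf_d(k)$ members. For $d=2$, take $k$ disjoint groups of $k$ nested rectangles. For $d\ge3$, take the family $\F$ above and replace each box by $\lfloor k/(Cn)\rfloor$ copies, shrunk by distinct small amounts.
\end{proof}

\section{Proof of Theorem~\ref{threshold}}

Multiplying all boxes by $[0,1]^{d-6}$, we see that it is enough to treat $d=6$. We start from the family $\G$ of Section~4 in dimension three, made closed, and use three more coordinates to attach a maximum matching to it.

Fix an admissible $n$ with $|T|/(Cn)\ge30r$, so that $\tau(\G)\ge30rN$. Then take $b$ so large that $\Delta=2pb$ satisfies $\Delta\ge|T|$ and $(e\Delta)^{|T|/\Delta}\le2^{1/|T|}$. The next lemma uses the method of Kleitman and Winston \cite{kw}, as applied to boxes in \cite{tomon}.

\begin{lemma}\label{count}
For $1\le i\le2N$, there are at most $(10N/i)^{2i}$ matchings of size $i$ in $\G$.
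\end{lemma}
\begin{proof}
If $i<N/|T|$, then $\binom{|T|N}i\le(e|T|N/i)^i\le(eN^2/i^2)^i$, and we are done. Assume that $i\ge N/|T|$.

Fix an order on $\G$. Given a matching $\I$, start with $\A=\G$ and $\mathcal S=\emptyset$. While $|\A|\ge4N$, delete from $\A$ the first box $B$ of maximum degree in the intersection graph of $\A$. If $B\in\I$, also add $B$ to $\mathcal S$ and delete from $\A$ all boxes that meet $B$. By Lemma~\ref{dense}, each such $B$ has degree at least $\Delta$. So at the end $|\mathcal S|\le|T|N/\Delta\le N$, $|\A|<4N$ and $\I\subseteq\mathcal S\cup\A$. The final $\mathcal S$ determines the whole run, and hence the final $\A$.

The number of possible sets $\mathcal S$ is at most $(e\Delta)^{|T|N/\Delta}\le2^{N/|T|}\le2^i$. Thus there are at most $2^i\binom{5N}i\le(10eN/i)^i$ matchings of size $i$. This suffices, since $10N/i\ge e$.
\end{proof}

Put $K=10N$. A \emph{label} is an element of $\Z_3\times\{1,\dots,K\}$.

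\begin{lemma}\label{labels}
Each $B\in\G$ can be given three labels $(j,a_j(B))$, $j\in\Z_3$, so that the boxes of every matching $\I$ in $\G$ carry at least $|\I|$ different labels.
\end{lemma}
\begin{proof}
Choose all $a_j(B)$ independently and uniformly. If a matching of size $i\le2N$ fails, then all its labels lie in some set of $i$ labels. For a given matching and a given set, the arithmetic--geometric mean inequality bounds the probability of this by $(i/3K)^{3i}$. By Lemma~\ref{count}, the probability that some matching fails is at most
\[
\sum_{i=1}^{2N}\Big(\frac{10N}i\Big)^{2i}\Big(\frac{3eK}i\Big)^i\Big(\frac i{3K}\Big)^{3i}=\sum_{i=1}^{2N}\Big(\frac e9\Big)^i<1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{threshold}]
Write points of $\R^6$ as $(x,y)$, with $x\in\R^3$ and $y=(y_j)_{j\in\Z_3}$, and put $\bar a=K+1-a$. For $B\in\G$ define
\[
F_B=B\times\prod_{j\in\Z_3}\big[-\overline{a_{j-1}(B)},\,a_j(B)\big].
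\]
For a label $(j,a)$, let $M_{j,a}$ be the box given by $x\in[0,1]^3$ and
\[
y_j\in[a,a+\tfrac12],\qquad y_{j+1}\in[-\bar a-\tfrac12,-\bar a],\qquad y_{j+2}\in[-K,K].
\]
Let $\M$ be the set of the $3K$ boxes $M_{j,a}$, and let $\F=\M\cup\{F_B:B\in\G\}$.

For $a\ne a'$, the boxes $M_{j,a}$ and $M_{j,a'}$ are separated in the coordinate $y_j$. For all $a,a'$, the boxes $M_{j,a}$ and $M_{j+1,a'}$ are separated in $y_{j+1}$. So $\M$ is a matching. The box $F_B$ meets $M_{j,a}$ if and only if $a_j(B)\ge a$ and $\overline{a_j(B)}\ge\bar a$, that is, if and only if $a_j(B)=a$. In this case $M_{j,a}$ contains the $2^4$ corners of $F_B$ with $y_j=a$ and $y_{j+1}=-\bar a$.

Each $F_B$ contains $B\times\{0\}$, so $F_B$ meets $F_{B'}$ exactly when $B$ meets $B'$. By Lemma~\ref{labels}, a matching in $\F$ that uses $i$ boxes $F_B$ must omit at least $i$ members of $\M$. Hence $\M$ is maximum and $\nu(\F)=30N$, while $\tau(\F)\ge\tau(\G)\ge30rN$.
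\end{proof}

\section{Proof of Theorem~\ref{nets}}

We first prove a robust variant of the planar lower bound of Pach and Tardos \cite{pt} for strong nets. We then take a product of many copies of this example in $\R^3$, arranged so that each point of a net can act as a point outside the given set in at most one factor. Let $D$ be a positive integer, and put $m=8(D+1)4^D$ and $n=D2^m$.

\begin{lemma}\label{planar}
There are a set $P$ of $n$ points in $(0,1)^2$ and a family $\mathcal R$ of rectangles in $[0,1]^2$, of depth at most $m$, with the following properties. Each rectangle contains exactly $D$ points of $P$, none on its boundary, and every $Y\subseteq P$ with $|Y|\le n/4$ misses more than $2^m$ of the rectangles.
\end{lemma}
\begin{proof}
Let $\mathcal R$ consist of the half-open dyadic rectangles of width $2^{-j}$ and height $2^{j-m}$, for $1\le j\le m$. Assign the first $m$ binary digits of the second coordinates so that each string is used by $D$ points. We choose the digits of the first coordinates in $m$ rounds. Before round $j$, each dyadic rectangle of width $2^{1-j}$ and height $2^{j-1-m}$ contains $D$ points. So each of the $2^{m-1}$ dyadic rectangles of width $2^{1-j}$ and height $2^{j-m}$ contains a group of $2D$ points. Independently for each group, send a uniformly random set of $D$ points to the left half and the others to the right half.

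Fix a set $Y$ of at most $n/4$ points, and let $Z$ be the number of members of $\mathcal R$ that it misses. In each round, whatever happened earlier, at least $2^{m-2}$ groups contain at most $D$ points of $Y$. For each such group, $Y$ misses the left half with probability at least $\binom{2D}D^{-1}\ge4^{-D}$. Hence
\[
\E2^{-Z}\le\big(1-\tfrac124^{-D}\big)^{m2^{m-2}}\le e^{-(D+1)2^m}.
\]
There are at most $2^n$ sets $Y$, so the probability that $Z\le2^m$ for one of them is at most $2^{n+2^m}e^{-(D+1)2^m}<1$. Fix an outcome in which this does not happen. Put the points at distinct positions in the interiors of their dyadic squares of side $2^{-m}$, and shrink the rectangles slightly to make them closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nets}]
It is enough to treat $d=3$, since a net in $\R^d$ projects to a net in $\R^3$. Choose pairwise disjoint closed squares $Q_p\subseteq[0,1]^2$ around the points $p\in P$, so small that each rectangle of $\mathcal R$ contains $Q_p$ or is disjoint from it. Let $\varphi_p$ be the positive homothety from $[0,1]^2$ onto $Q_p$. Let $\psi_p$, $p\in P$, be increasing affine maps from $[0,1]$ onto pairwise disjoint subintervals. Put $K=Dm$ and
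\[
P^*=\big\{\big(\varphi_{p_1}\cdots\varphi_{p_K}(0),\ \psi_{p_K}\cdots\psi_{p_1}(0)\big):p_1,\dots,p_K\in P\big\}\subseteq\R^2\times\R,
\]
where products denote composition. Then $|P^*|=n^K$. Put $\e_D=D/n^K$, and let $X$ be a weak $\e_D$-net for $P^*$.

For $1\le j\le K$ and a choice of $p_i\in P$ for all $i\ne j$, consider the map
\[
\Phi=(\varphi_{p_1}\cdots\varphi_{p_{j-1}})\times(\psi_{p_K}\cdots\psi_{p_{j+1}}),
\]
and call $\Phi([0,1]^3)$ a \emph{$j$-frame}. The $n^{K-1}$ $j$-frames are pairwise disjoint. For $R\in\mathcal R$, the box $\Phi(R\times[0,1])$ contains the $D$ points of $P^*$ with the chosen $p_i$ and with $p_j\in R$. So $X$ meets this box.

Let $C_0=[0,1]^2$, and let $C_j$ be the union of all squares $\varphi_{p_1}\cdots\varphi_{p_j}(C_0)$. Call a point of $X$ \emph{$j$-stray} if its projection to $\R^2$ lies in $C_{j-1}\setminus C_j$. The sets $C_j$ decrease, so no point is $j$-stray for two values of $j$. Fix $j$ such that at most $|X|/K$ points are $j$-stray.

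Take a $j$-frame, apply $\Phi^{-1}$ to the points of $X$ in it, and project to $\R^2$. The result is a cover of $\mathcal R$. A point that is not $j$-stray lands in some $Q_p$, and so pierces the same rectangles as $p$. If the frame contains at most $n/4$ points of $X$, then by Lemma~\ref{planar} its $j$-stray points must pierce more than $2^m$ rectangles, so there are more than $2^m/m=n/K$ of them. Thus every $j$-frame contains more than $n/4$ points of $X$ or more than $n/K$ points that are $j$-stray. Counting frames,
\[
n^{K-1}\le\frac{4|X|}n+\frac{|X|}K\cdot\frac Kn,\qquad\text{and so}\qquad|X|\ge\frac{n^K}5=\frac D{5\e_D}.
\]

Finally, given a small $\e$, take the largest $D$ with $\e_D\ge\e$. Since $\log\log(1/\e_{D+1})=O(D)$, we have $D=\Omega(\log\log\frac1\e)$. Take $\lfloor\e_D/\e\rfloor$ translates of $P^*$ placed far apart. Each of the boxes used above, in each translate, contains at least an $\e$-fraction of all the points. A weak $\e$-net therefore has at least $\lfloor\e_D/\e\rfloor D/(5\e_D)\ge D/(10\e)$ points.
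\end{proof}

The boxes used in this proof form a family with $\tau^*\le1/\e$ and $\tau\ge D/(10\e)$, so the second bound in Theorem~\ref{ezra} is tight as well.

\begin{thebibliography}{99}

\bibitem{agrr} D. Ajwani, R. Gajjala, R. Raman and S. Ray, Counterexamples to Wegner's conjecture for rectangles, arXiv:2606.17854, 2026.

\bibitem{aes} B. Aronov, E. Ezra and M. Sharir, Small-size $\e$-nets for axis-parallel rectangles and boxes, \emph{SIAM J. Comput.} 39 (2010), 3248--3282.

\bibitem{behw} A. Blumer, A. Ehrenfeucht, D. Haussler and M. K. Warmuth, Learnability and the Vapnik--Chervonenkis dimension, \emph{J. ACM} 36 (1989), 929--965.

\bibitem{chanhar} T. M. Chan and S. Har-Peled, Approximation algorithms for maximum independent set of pseudo-disks, \emph{Discrete Comput. Geom.} 48 (2012), 373--392.

\bibitem{csz} M. Chudnovsky, S. Spirkl and S. Zerbib, Piercing axis-parallel boxes, \emph{Electron. J. Combin.} 25 (2018), P1.70; arXiv:1705.00089.

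\bibitem{cfps} J. Correa, L. Feuilloley, P. P\'erez-Lantero and J. A. Soto, Independent and hitting sets of rectangles intersecting a diagonal line: algorithms and complexity, \emph{Discrete Comput. Geom.} 53 (2015), 344--365.

\bibitem{ezra} E. Ezra, A note about weak $\e$-nets for axis-parallel boxes in $d$-space, \emph{Inform. Process. Lett.} 110 (2010), 835--840.

\bibitem{gl} A. Gy\'arf\'as and J. Lehel, Covering and coloring problems for relatives of intervals, \emph{Discrete Math.} 55 (1985), 167--180.

\bibitem{hw} D. Haussler and E. Welzl, $\e$-nets and simplex range queries, \emph{Discrete Comput. Geom.} 2 (1987), 127--151.

\bibitem{karolyi} G. K\'arolyi, On point covers of parallel rectangles, \emph{Period. Math. Hungar.} 23 (1991), 105--107.

\bibitem{kw} D. J. Kleitman and K. J. Winston, On the number of graphs without 4-cycles, \emph{Discrete Math.} 41 (1982), 167--172.

\bibitem{lovasz} L. Lov\'asz, On the Shannon capacity of a graph, \emph{IEEE Trans. Inform. Theory} 25 (1979), 1--7.

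\bibitem{ms} T. S. Motzkin and E. G. Straus, Maxima for graphs and a new proof of a theorem of Tur\'an, \emph{Canad. J. Math.} 17 (1965), 533--540.

\bibitem{pt} J. Pach and G. Tardos, Tight lower bounds for the size of epsilon-nets, \emph{J. Amer. Math. Soc.} 26 (2013), 645--658.

\bibitem{pr} E. Pyrga and S. Ray, New existence proofs for $\e$-nets, \emph{Proc. 24th Symposium on Computational Geometry} (2008), 199--207.

\bibitem{rek} W. Rao, T. Eom and M. Kim, Piercing boxes and products of trees, arXiv:2610.16703, 2026.

\bibitem{tomon} I. Tomon, Lower bounds for piercing and coloring boxes, \emph{Adv. Math.} 435 (2023); arXiv:2209.09887.

\bibitem{tomon2} I. Tomon, Geometric triangle-free graphs of large chromatic number, arXiv:2610.03517, 2026.

\bibitem{wegner} G. Wegner, \"Uber eine kombinatorisch-geometrische Frage von Hadwiger und Debrunner, \emph{Israel J. Math.} 3 (1965), 187--198.

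\bibitem{zerbib} S. Zerbib, A linear bound for piercing axis-parallel rectangles, arXiv:2612.25000, 2026.

\end{thebibliography}

\end{document}
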